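\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Aff}{Aff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On reducible integral fibers of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial with rational coefficients, and let $\Red(f)$ be the set of
integers $a$ such that $f(x)-a$ is reducible over $\Q$. We determine $\Red(f)$ up to a
finite set for every $f$, completing the solution of the Hilbert--Siegel problem.
Apart from the values of the left compositional factors of $f$, the only contributions
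come from four explicit families of left factors, of degrees $4$, $5$, $8$ and $8$.
\end{abstract}
\maketitle

\section{Introduction}
Let $f\in\Q[x]$ be a polynomial of degree at least two. Denote by $\Red(f)$ the set of
integers $a$ for which $f(x)-a$ is reducible over $\Q$, and call $F\in\Q[x]$ a left
factor of $f$ if $f=F\circ h$ for some $h\in\Q[x]$. By Hilbert's irreducibility theorem,
$\Red(f)$ has density zero. Still, it is often infinite, since it contains
$F(\Q)\cap\Z$ for every left factor $F$ of degree at least two. The identity
$$x^4+4u^4=(x^2+2ux+2u^2)(x^2-2ux+2u^2)$$
shows that there are other sources of reducibility as well. The problem of describing
$\Red(f)$ up to a finite set goes back to Fried \cite{f74} and is known as the
Hilbert--Siegel problem.

For indecomposable $f$, Fried showed that $\Red(f)\setminus f(\Q)$ is finite unless
$\deg f=5$, and the exceptions of degree five were studied by D\`ebes and Fried
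(see \cite{df}, and M\"uller \cite{m99}, \cite{m02} for more general results of this type).
The decomposable case turned out to be much harder. K\"onig and Neftin \cite{kn} treated
compositions of indecomposable polynomials of degree at least five that are not linearly
related to powers or to Chebyshev polynomials. The strongest result known to us is that
of Behajaina, K\"onig and Neftin \cite{bkn}. From their solution of the
Davenport--Lewis--Schinzel problem on the reducibility of $f(x)-g(y)$, they derived a
description of $\Red(f)$ under a restriction on the composition factors of small degree,
which leaves out polynomials with factors of degree $2$ or $4$.

In this paper we solve the problem with no restrictions on $f$.

\begin{theorem}\label{main}
Let $f\in\Q[x]$, $\deg f\geq2$. For all but finitely many integers $a$, the polynomial
$f(x)-a$ is reducible over $\Q$ if and only if there exist $P,h\in\Q[x]$ and
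$\lambda,\nu,b\in\Q$ such that
$$f=\lambda\,(P\circ h)+\nu,\qquad a=\lambda b+\nu,$$
and one of the following conditions holds for some $r,s,u,v\in\Q$.
\smallskip

\noindent 1. $\deg P\geq 2$ and $b=P(u)$.
\smallskip

\noindent 2. $P=(x^2+r)^2$ and $b=-4u^2(u^2+r)$.
\smallskip

\noindent 3. $P=(x^2-r)^2(x+s)$ and
$$b=r^2s+(2u+s)w^2-(u+s)(u^2-2r)w,$$
where $v^2=5u^2+8su+4s^2-4r$ and $2w=3u^2+2su-2r+uv$.
\smallskip

\noindent 4. $P=x^2(x^2+r)^2(x^2+s)$ and
$$b=-\tfrac14\,(u^2-v^2+r)^2\big((u+v)^2+r\big)^2,$$
where $u^2-2v^2=s-2r$.
\smallskip

\noindent 5. $P=\big((x^2-r)^2+2s(x^3-3rx)\big)^2$ and
$$b=\tfrac14\,(u^2-4w)\big(u^3+2su^2-2ru-6rs-2(u+s)w\big)^2,$$
where $v^2=2u^2+8su+9s^2-4r$ and $2w=2u^2+3su-2r+uv$.
\end{theorem}

In particular, if $\deg f$ is divisible neither by $4$ nor by $5$, then the values of left
factors account for all but finitely many elements of $\Red(f)$. Case 2 contains the
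classical examples of Capelli and of Davenport, Lewis and Schinzel \cite{dls}, and case 3
is the exception of \cite{df}. Cases 4 and 5 cannot be omitted either, as we check at the
end of the paper. We claim no priority for individual examples; the point of the theorem
is that the list is complete. Since the proof uses Siegel's theorem, it gives no bound for
the finitely many exceptional integers.

Theorem \ref{main} has the following consequence for the iterates $f^{\circ k}$ of an
arbitrary polynomial. For restricted classes of $f$, results of this kind were obtained in
\cite{kn}, \cite{bkn}.

\begin{corollary}\label{dyn}
For every $f\in\Q[x]$ with $\deg f\geq2$ and every $k\geq3$, the set
$\Red(f^{\circ k})\setminus\Red(f^{\circ3})$ is finite. For $f=x^2-1$ the set
$\Red(f^{\circ 3})\setminus\Red(f^{\circ2})$ is infinite.
\end{corollary}

Our setting resembles that of Pakovich \cite{pak}. He identifies the polynomial
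functions on the circle $u^2+v^2=1$ with the Laurent polynomials satisfying
\begin{equation}\label{self}
\bar L(1/z)=L(z),
\end{equation}
and studies them by means of this symmetry and of the two cycles at infinity in the
monodromy group. By Siegel's theorem, the infinite families in $\Red(f)$ come from
polynomial functions on a line or on a Pell conic. The latter functions are again Laurent
polynomials satisfying \eqref{self}, with the bar now standing for conjugation in a real
quadratic field. A factor of $f(x)-a$ therefore corresponds to a subset of $\Z/n\Z$ whose
orbit under the monodromy group consists of the translates of one set or of two conjugate
sets. We show that for a minimal left factor this orbit is a combinatorial design, and
that few such designs exist.

The use of multipliers and designs in the indecomposable case is due to Fried \cite{f73},
\cite{f74}. Passing to a minimal left factor and examining the kernel of the action on
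blocks is also the strategy of \cite{kn}, \cite{bkn}. What replaces the estimates for the
size of the kernel in the solvable cases is a counting identity, which we obtain from a
theorem of Muzychuk on Schur rings. That theorem was applied to monodromy groups of
polynomials in \cite{pm}. The results of \cite{kn} and \cite{bkn} are not used below.

The paper has two further sections. In the second section we reduce the problem to a
question about subsets of $\Z/n\Z$. In the third section we answer this question
(Theorem \ref{class}) and deduce Theorem \ref{main} and Corollary \ref{dyn}.

\section{Reducible fibers over $\Z$ and self-conjugate Laurent polynomials}
We write $\Z_n=\Z/n\Z$ and denote by $\Aff(n)$ the group of maps
$k\mapsto\alpha k+\beta$, where $\alpha\in\Z_n^*$, $\beta\in\Z_n$. We call $\alpha$ the
multiplier of such a map. For $F\in\Q[x]$ of degree $n\geq2$, let $\cN_F$ be the
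splitting field of $F(x)-t$ over $\Q(t)$, and let $A_F$ be its Galois group. The following
lemma is classical.

\begin{lemma}\label{inf}
The roots $x_k$, $k\in\Z_n$, of $F(x)-t$ can be numbered so that the Galois group of
$F(x)-t$ over $\Q((1/t))$ is $\Aff(n)$. In particular, $\Aff(n)\subseteq A_F$. The
algebraic closure of $\Q$ in the splitting field over $\Q((1/t))$ is $\Q(\zeta)$, where
$\zeta=e^{2\pi i/n}$, and an element with multiplier $\alpha$ sends $\zeta$ to
$\zeta^\alpha$.
\end{lemma}

\begin{proof}
Let $c$ be the leading coefficient of $F$, and let $\rho^n=t/c$. There is a series
$\psi(\rho)=\rho+c_0+c_1\rho^{-1}+\dots$ with rational coefficients such that
$F(\psi(\rho))=c\rho^n$. Put $x_k=\psi(\zeta^k\rho)$. The field $\Q(\zeta)((1/\rho))$ is
Galois over $\Q((1/t))$, and its automorphisms are given by $\zeta\mapsto\zeta^\alpha$,
$\rho\mapsto\zeta^\beta\rho$. Such an automorphism sends $x_k$ to $x_{\alpha k+\beta}$.
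Since this action is faithful, $\Q(\zeta)((1/\rho))$ is the splitting field.
\end{proof}

From now on $A_F$ acts on $\Z_n$. As it contains all translations, each of its
imprimitivity systems consists of the cosets of a subgroup. By the L\"uroth theorem,
these systems correspond to decompositions $F=F_1\circ h$ in $\Q[x]$. The blocks are the
sets of roots on which $h$ is constant, and they are permuted in the same way as the
roots of $F_1(x)-t$.

We use Siegel's theorem in the following form (see \cite{sie}, \cite[Ch.~8]{lang},
\cite{m02}).

\begin{theorem}\label{siegel}
Let $E$ be a finite extension of $\Q(t)$ having a place of degree one over $t=a$ for
infinitely many $a\in\Z$. Then $E=\Q(y)$ for some $y$, and the rational function $g$
defined by $t=g(y)$ has either exactly one pole, or exactly two poles, which are conjugate
irrational elements of a real quadratic field. \qed
\end{theorem}

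\begin{lemma}\label{poles}
Let $U\subseteq A_F$ be a subgroup whose fixed field $E$ satisfies the hypothesis of
Theorem \ref{siegel}. Then $\Aff(n)$ is transitive on $A_F/U$, and the multipliers of the
elements of $U\cap\Aff(n)$ form a subgroup of index at most two in $\Z_n^*$
containing $-1$.
\end{lemma}

\begin{proof}
If $g$ has one pole, then $E$ has a single place over $t=\infty$, with residue field $\Q$.
Suppose that $g$ has two poles $\eta,\bar\eta\in\Q(\sqrt\delta)$, $\delta>0$, and set
$z=(y-\eta)/(y-\bar\eta)$. Then $t=L(z)$ for a Laurent polynomial $L$ over
$\Q(\sqrt\delta)$. The automorphism of $E(\sqrt\delta)$ over $E$ sends $z$ to $1/z$. Thus
$L$ satisfies \eqref{self}, and its poles $0$ and $\infty$ are interchanged. So $E$ again
has a single place over $t=\infty$, and the completion at this place is
$\Q(\sqrt\delta)((z))$.

By Lemma \ref{inf}, the places of $E$ over $t=\infty$ correspond to the orbits of
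$\Aff(n)$ on $A_F/U$. Hence there is only one orbit, and the completion is the fixed field
of $U\cap\Aff(n)$. The algebraic closure of $\Q$ in this field is the subfield of
$\Q(\zeta)$ fixed by the multipliers of $U\cap\Aff(n)$. This subfield is therefore $\Q$ or
$\Q(\sqrt\delta)$. In both cases it is real and has degree at most two.
\end{proof}

In the second case, the translations have two orbits on $A_F/U$. These are the two cycles
of $L$ at infinity, and the conjugation interchanges them.

\begin{definition}
Let $A$ be a permutation group on $\Z_n$ containing $\Aff(n)$. Let
$S\subsetneq\Z_n$, let $U$ be the stabilizer of $S$ in $A$, and let $\cS$ be the $A$-orbit
of $S$. We call $S$ admissible if the following conditions hold.
\begin{enumerate}
\item[(A1)] $S$ is an orbit of $U$ of the least possible length.
\item[(A2)] $U$ is transitive on the blocks of every imprimitivity system of $A$ whose
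blocks have more than one point.
\item[(A3)] $\Aff(n)$ is transitive on $\cS$, and the multipliers of the group
$\Gamma=U\cap\Aff(n)$ form a subgroup $Z\subseteq\Z_n^*$ of index at most two
containing $-1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{red}
Let $f\in\Q[x]$, $\deg f\geq2$. There are finitely many pairs $(F,S)$, where $F$ is a left
factor of $f$ and $S$ is admissible for $A_F$, with the following properties. For each
pair, the fixed field $\cN_F^U$ of the stabilizer of $S$ is a rational function field over
$\Q$. For all but finitely many $a\in\Red(f)$, there are such a pair and a place of
$\cN_F$ over $t=a$ at which all coefficients of $\prod_{k\in S}(x-x_k)$ take rational
values.
\end{proposition}

\begin{proof}
Up to linear changes of the variable, $f$ has finitely many left factors, and we fix their
representatives. Let $a\in\Red(f)$ be such that $f(x)-a$ has no multiple roots. Choose a
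left factor $F$ of the least degree for which $F(x)-a$ is reducible, and a place of $\cN_F$
over $t=a$. Its decomposition group $D\subseteq A_F$ acts on $\Z_n$ as the Galois group of
$F(x)-a$ acts on the roots. Hence $D$ is intransitive. If $F=F_1\circ h$ with $\deg h>1$,
then $F_1(x)-a$ is irreducible, so $D$ is transitive on the corresponding blocks.

Let $S$ be a shortest orbit of $D$. Its stabilizer $U$ contains $D$, so (A1) and (A2)
hold. Furthermore, the restriction of our place to $\cN_F^U$ has degree one, and the
coefficients in question lie in this field and are integral over $\Q[t]$. Only finitely
many pairs $(F,S)$ arise in this way. After discarding finitely many $a$, we may assume
that each pair arises from infinitely many $a$. It remains to apply Theorem \ref{siegel}
and Lemma \ref{poles}.
\end{proof}

\section{Admissible sets in $\Z_n$ and reducible fibers over $\Z$}
Let $A$ be any permutation group on $\Z_n$, $n\geq2$, containing $\Aff(n)$. A subgroup of
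$\Z_n$ is called an $A$-subgroup if its cosets form an imprimitivity system of $A$. The
trivial systems are allowed.

We begin by recalling two results. The orbits of the stabilizer $A_0$ of the point $0$
span a Schur ring over $\Z_n$. This ring is rational, since $A_0$ contains all
multiplications by units. For such rings the main theorem of \cite{muz} reads as follows
(see also \cite{pm}).

\begin{theorem}\label{muz}
Every $A_0$-invariant function on $\Z_n$ is a linear combination of characteristic
functions of $A$-subgroups. \qed
\end{theorem}

The second result is due to Feit \cite{feit} and Jones \cite{jones}. It is the only point
where the classification of finite simple groups enters.

\begin{theorem}\label{jones}
A primitive group $G$ of degree $m$ containing an $m$-cycle is one of the following:
a subgroup of ${\rm AGL}_1(m)$ with $m$ prime; the alternating or the symmetric group; a
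group between ${\rm PGL}_k(q)$ and ${\rm P\Gamma L}_k(q)$ acting on the projective space,
$k\geq2$; ${\rm PSL}_2(11)$ or $M_{11}$ with $m=11$; $M_{23}$ with $m=23$. \qed
\end{theorem}

We also use Fisher's inequality: a non-empty family of proper non-empty subsets of an
$m$-set that is invariant under a doubly transitive group has at least $m$ members.

\smallskip
Fix an admissible set $S$, and let $U,\cS,\Gamma,Z$ be as in the definition.

\begin{lemma}\label{atom}
There is exactly one minimal non-zero $A$-subgroup.
\end{lemma}

\begin{proof}
Two distinct minimal ones intersect trivially, so their orders $m_1,m_2$ are coprime. By
(A2), the set $S$ meets all cosets of each of them in the same number of points. Hence
$m_1|S|/n$ and $m_2|S|/n$ are integers. Then so is $|S|/n$, which is impossible.
\end{proof}

Denote this subgroup by $H$, and set $m=|H|$, $d=n/m$. In what follows a block means a
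coset of $H$, that is, a residue class modulo $d$. Every $T\in\cS$ meets every block in
the same number $j$ of points. We put $\mu=j/m$. By (A1) we have $0<\mu\leq1/2$.

\begin{lemma}\label{design}
The following statements hold.
\begin{enumerate}
\item[a)] The stabilizer $A_k$ of a point $k$ is transitive on the remaining points of the
block of $k$. Its orbits outside this block are unions of blocks.
\item[b)] Two points from different blocks lie in exactly $\mu^2|\cS|$ members of $\cS$.
\item[c)] $\Gamma$ contains no non-trivial translation. Thus $\Gamma\cong Z$ is abelian,
and $|\cS|=n\,[\Z_n^*:Z]$ equals $n$ or $2n$.
\item[d)] If $J\subseteq\Z_n$ is a subgroup with $J\cap H=0$, then
\begin{equation}\label{count}
\frac1{|S|}\sum_{k\in S}\big(|S\cap(k+J)|-1\big)=\mu\,(|J|-1).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Every non-zero $A$-subgroup contains $H$. By Theorem \ref{muz}, an $A_0$-invariant
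function is therefore constant on $H\setminus\{0\}$ and on every other block. This gives a).

Fix a point $k$. The number of members of $\cS$ containing $k$ and $k'$ is an
$A_k$-invariant function of $k'$. Hence it is constant on any block not containing $k$.
Its sum over such a block is $j\mu|\cS|$, which gives b).

Suppose that $S+k=S$ with $k\neq0$. Since $\Aff(n)$ is transitive on $\cS$ and normalizes
every group of translations, $T+k=T$ for all $T\in\cS$. So every member containing $0$
contains $k$. By b) this forces $k\in H$. Then by a) every member containing $0$ contains
$H$, contrary to $j<m$. This proves c).

Finally, the number of pairs $(k,k')\in T\times T$ with $k'-k\in J\setminus\{0\}$ is the
same for all $T\in\cS$, again by the transitivity of $\Aff(n)$. Summing over $T$ and using
b), we see that this number is $n(|J|-1)\mu^2$. Since $|S|=n\mu$, we obtain d).
\end{proof}

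Write $n=2^en'$ with $n'$ odd, and identify $\Z_n$ with $\Z_{2^e}\times\Z_{n'}$. By (A3),
$\Gamma$ contains an element $\tau$ with multiplier $-1$. Replacing $S$ by a translate, we
may assume that
\begin{equation}\label{tau}
\tau(i,k)=(c-i,-k),\qquad c\in\{0,1\}.
\end{equation}
Every element of $\Gamma$ commutes with $\tau$, and therefore acts on the factor $\Z_{n'}$
as multiplication by its multiplier.

\begin{lemma}\label{odd}
Let $\ell$ be an odd prime such that $\ell\mid d$ and $\ell^2\mid n$. Then $\ell\mid m$
and $\ell\mid j$.
\end{lemma}

\begin{proof}
The unit $1+n/\ell$ has odd order $\ell$, so it lies in $Z$. The corresponding element of
$\Gamma$ acts on $\Z_{2^e}$ as a translation of odd order, that is, trivially. Hence this
element is the map $k\mapsto(1+n/\ell)k$. Let $J\subset\Z_n$ be the subgroup of order
$\ell$. We see that $k+J\subseteq S$ whenever $k\in S$ and $\ell\nmid k$. Since
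$\ell\mid d$, the points $k$ with $\ell\nmid k$ fill up whole blocks, and they include
exactly $(1-1/\ell)|S|$ points of $S$.

If $\ell\nmid m$, then \eqref{count} gives $1-1/\ell\leq\mu\leq1/2$, which is false. Hence
$J\subseteq H$. The intersection of $S$ with the block $1+H$ is then a union of cosets of
$J$, so $\ell\mid j$.
\end{proof}

We call a set meeting every block in exactly one point a transversal.

\begin{proposition}\label{one}
If $j=1$ and $d>1$, then $(n,m)$ is one of the pairs $(4,2)$, $(8,2)$, $(8,4)$, and $\cS$
is the set of all transversals.
\end{proposition}

\begin{proof}
By parts b) and c) of Lemma \ref{design}, $m^2$ divides $2n$, that is, $m\mid 2d$. It
follows from Lemma \ref{odd} that $m$ is a power of two and that $n'$ is squarefree. In
particular $H\subseteq\Z_{2^e}$, and the set
$$S_0=\{i\in\Z_{2^e}:\ (i,0)\in S\}$$
contains exactly one point of each coset of $H$ in $\Z_{2^e}$. The group $\Gamma$ acts on
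$\Z_{2^e}$ by affine maps preserving $S_0$. No non-trivial translation preserves $S_0$,
because a suitable power of it is the translation by $2^{e-1}\in H$.

Assume first that $e\geq3$. Then $d$ is even, so $S_0$ has both even and odd elements.
Suppose that some $\gamma\in\Gamma$ acts on $\Z_{2^e}$ as
$i\mapsto(1+2^{e-1})i+\beta$. Then $\gamma^2$ acts as the translation by
$2(1+2^{e-2})\beta$, whence $2\beta=0$. Thus $\gamma$ adds $2^{e-1}$ to all points of one
parity and cannot preserve $S_0$. So no element of $Z$ is congruent to $1+2^{e-1}$ modulo
$2^e$. Consequently, $Z$ is the preimage of a subgroup of index two in $\Z_{2^e}^*$, and
$1+2^{e-1}$ is not a square modulo $2^e$. This yields
$$e=3,\qquad |\cS|=2n,\qquad m\in\{2,4\},$$
and $Z$ contains all units congruent to $1$ modulo $8$.

Still assuming $e=3$, let $\ell$ be a prime divisor of $n'$, and let $J$ be the subgroup
of order $\ell$. An element of $\Gamma$ whose multiplier is congruent to $1$ modulo
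$n/\ell$ acts on $\Z_8$ as a translation, hence trivially. So $S$ is invariant under
multiplication by all such units. Therefore $|S\cap(k+J)|\geq\ell-1$ whenever $k\in S$ and
$\ell\nmid k$, and \eqref{count} gives
$$\Big(1-\frac1\ell\Big)(\ell-2)\leq\frac{\ell-1}{m}.$$
This forces $\ell=3$ and $m=2$. Thus either $(n,m)=(8,4)$, or $m=2$ and $n'\in\{1,3\}$.

If $e\leq2$, then $m=2$, since $m^2\mid2n$. It remains to consider the case $m=2$,
$e\leq3$. For $i\in\Z_{2^e}$ put
$$\Sigma_i=2\,\big|S\cap(\{i\}\times\Z_{n'})\big|-n'.$$
Since $S$ is a transversal, $\Sigma_{i+2^{e-1}}=-\Sigma_i$. Formula \eqref{count} with
$J=\Z_{n'}$ is equivalent to
\begin{equation}\label{sq}
\sum_i\Sigma_i^2=2^en'.
\end{equation}
If $e\geq2$, then $c=1$ in \eqref{tau}, for otherwise $\tau$ would interchange the two
points of the block $\{(\pm2^{e-2},0)\}$. In this case $\Sigma_{1-i}=\Sigma_i$.

For $e=1$ and $e=2$, all $\Sigma_i^2$ are thus equal, and \eqref{sq} shows that $n'$ is a
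square. As $n'$ is squarefree, $n'=1$, and $n=4$ because $d>1$. For $e=3$, equality
\eqref{sq} becomes $\Sigma_0^2+\Sigma_2^2=2n'$. This excludes $n'=3$, so $n=8$.

In the three cases obtained, the number $m^d$ of all transversals is $4$, $16$, $16$,
respectively. By Lemma \ref{design}, c) for $n=4$, and by the equality $|\cS|=2n$ for
$n=8$, they all belong to $\cS$.
\end{proof}

For a block $B$, denote by $A^B$ the group induced on $B$ by the stabilizer of $B$.

\begin{lemma}\label{prim}
If $j\geq2$, then $A^B$ is triply transitive. Either $m=4$ and $A^B$ is the symmetric
group, or $m\geq5$ and $A^B$ is almost simple, its socle $M$ being the alternating group
or ${\rm PSL}_2(q)$ with $m=q+1$.
\end{lemma}

\begin{proof}
We may take $B=H$. The group $A^B$ is primitive by the minimality of $H$, and it contains
$\Aff(m)$. So Theorem \ref{jones} applies.

Suppose that $m$ is prime and $A^B\subseteq{\rm AGL}_1(m)$. The stabilizer of $B$ in $U$
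preserves $S\cap B$, so it is intransitive on $B$ and hence fixes a point of $B$. The
$U$-orbit of this point has length $d$, and (A1) gives $j=1$, contrary to the assumption.

Further, $A^B$ contains the involution $k\mapsto-k$, which has one or two fixed points.
Involutions of ${\rm PSL}_2(11)$, $M_{11}$ and $M_{23}$ have at least three fixed points.
The same is true for an involution in ${\rm P\Gamma L}_k(q)$, $k\geq3$, that has a fixed
point: if it is linear, it has an eigenspace of dimension at least two, and otherwise it
fixes a Baer subgeometry. Only the groups in the statement remain.
\end{proof}

\begin{proposition}\label{two}
If $j\geq2$, then $n=m=5$ and $\cS$ is the set of all two-element subsets.
\end{proposition}

\begin{proof}
Let first $d=1$, so that $A$ is triply transitive. The members of $\cS$ containing $0$,
with $0$ removed, form a family invariant under the doubly transitive group $A_0$.
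Fisher's inequality gives
$$n-1\leq |\cS|\,j/n\leq2j\leq n.$$
Hence $|\cS|=2n$, and $n=2j$ or $n=2j+1$. If $n=2j$, the number of members containing two
given points is $2j(j-1)/(2j-1)$, which is not an integer. If $n=2j+1$, the number of
members containing three given points is $(j-1)(j-2)/(2j-1)$, which is an integer only for
$j=2$. Then $n=5$ and $|\cS|=10$, as required.

Now let $d>1$. We show that this is impossible. Let $K$ be the kernel of the action of $A$
on the set of blocks, and let $\sigma(k)=k+1$. The element $\sigma^d$ lies in $K$ and acts
on every block as an $m$-cycle. We will use the following remark.
\begin{quote}
$(*)$ If $N$ is a normal subgroup of $A$ contained in $K$, and $B'$ is a block not
containing the point $k$, then $N_k$ cannot have exactly one fixed point in $B'$.
\end{quote}
Indeed, the stabilizer of $B'$ in $A_k$ normalizes $N_k$, and it is transitive on $B'$ by
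Lemma \ref{design}, a).

\smallskip
\noindent{\it The case $m\geq5$.}
Let $N\subseteq K$ be a minimal normal subgroup of $A$. It is a direct product of
isomorphic simple groups, and it induces a non-trivial normal subgroup of $A^B$ on each
block $B$. By Lemma \ref{prim}, this subgroup is the socle $M$. Hence $N$ is a direct
product of copies of $M$, exactly one of which acts non-trivially on any given block.

Suppose that one factor $M_1$ acts non-trivially on two blocks $B$ and $B'$. The two
actions differ by an automorphism of $M$. Unless $M$ is the alternating group of degree
$m=6$, every automorphism of $M$ is induced by a permutation of the $m$ points, so the
actions are equivalent. They are equivalent in the remaining case too. Indeed, in both
actions the automorphism of $M_1$ induced by $\sigma^d$ is conjugation by a $6$-cycle,
whereas an outer automorphism of the symmetric group of degree six does not send
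$6$-cycles to $6$-cycles. Since $M$ is doubly transitive, for $k\in B$ the group $N_k$ then
has exactly one fixed point in $B'$. This contradicts $(*)$.

So $N=M^d$, with one factor for each block. By Fisher's inequality, the $N$-orbit of $S$
has at least $m^d$ members. But $m^d>2md\geq|\cS|$ for $m\geq5$ and $d\geq2$.

\smallskip
\noindent{\it The case $m=4$.}
Here $j=2$. The group $K$ induces the symmetric group on every block, since its image is a
normal subgroup containing a $4$-cycle. Let $\Pi_B$ be the set of the three splittings of
a block $B$ into two pairs. Let $W$ be the kernel of the action of $K$ on the union of all
$\Pi_B$, and put $\bar K=K/W$. Since $\sigma^{2d}\in W$, the group $W$ induces the Klein
four-group on every block. Each $T\in\cS$ selects a splitting $\pi_T(B)\in\Pi_B$ in every
block, namely the one containing the pair $T\cap B$.

Let $R\subseteq\bar K$ consist of the elements acting evenly on every $\Pi_B$. This is a
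$3$-group. It contains the commutator subgroup of $\bar K$, so it is non-trivial on every
$\Pi_B$. It acts freely on the set $\{\pi_T:T\in\cS\}$, whose cardinality divides $|\cS|$
and hence $2n$. As $9\nmid n$ by Lemma \ref{odd}, we get $|R|=3$. An element of $\bar K$
is odd on $\Pi_B$ exactly when it inverts $R$, and this condition does not depend on $B$.
Therefore $\bar K$ is the symmetric group of degree three, acting faithfully on each
$\Pi_B$. The $d$th power of the automorphism of $\bar K$ induced by $\sigma$ has order two.
Since the automorphism group of $\bar K$ is isomorphic to $\bar K$, it follows that $d$ is
odd.

Identify all the sets $\Pi_B$ with $\{1,2,3\}$ in the unique $K$-equivariant way for which
$\sigma^d$ fixes $1$. Then $1$ is the splitting into cosets of $\{0,n/2\}$, which is
preserved by $\Aff(n)$. So the number of blocks with $\pi_T(B)=1$ does not depend on $T$.
Applying elements of $K$, we see that $\pi_S$ takes each of its three possible values on
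$d/3$ blocks. In particular $K\cap U\subseteq W$, and the $K$-orbit of $S$ has length
$6\,[W:W\cap U]$. This length divides $|\cS|$, hence $8d$. Thus
$$[W:W\cap U]\leq4.$$

Let $\chi_{B,i}:W\to\Z_2$ describe the action of $W$ on the two pairs of the $i$th
splitting of $B$. These are the three non-zero characters of the four-group induced on $B$,
so their sum is zero, and $\bar K$ permutes them through the index $i$. Choose blocks
$B_1,B_2,B_3$ with $\pi_S(B_i)=i$. The characters $\chi_{B_i,i}$ vanish on $W\cap U$. They
are distinct, since their stabilizers in $\bar K$ are distinct. Therefore
$$\chi_{B_1,1}+\chi_{B_2,2}+\chi_{B_3,3}=0.$$
Applying the transposition $(2\,3)$ and adding the two equalities, we obtain
$\chi_{B_2,1}=\chi_{B_3,1}$. Hence $\chi_{B_2,i}=\chi_{B_3,i}$ for all $i$, and $W$ has
the same kernel on $B_2$ and on $B_3$. The same is true for $K$, because its kernel on any
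block lies in $W$. Thus $K$ acts on $B_2$ and $B_3$ through one and the same symmetric
group of degree four. All faithful actions of this group on four points are equivalent, so
$(*)$ fails for $N=K$.
\end{proof}

Since $j=d=1$ means that $|S|=1$, Propositions \ref{one} and \ref{two} give the following
result.

\begin{theorem}\label{class}
If $S$ is admissible and $|S|>1$, then either $n=5$ and $|S|=2$, or $S$ is a transversal
of an imprimitivity system with blocks of size $m$, where $(n,m)$ is $(4,2)$, $(8,2)$ or
$(8,4)$. \qed
\end{theorem}

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
Fix a pair $(F,S)$ from Proposition \ref{red}, and consider the integers $a$ attached to
it. Set
$$\phi(x)=\prod_{k\in S}(x-x_k).$$
The remainder of $F$ on division by $\phi$ is $t$. Hence the rational field $E=\cN_F^U$ is
generated over $\Q$ by the coefficients of $\phi$. We denote these coefficients and their
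rational values at $t=a$ by the same letters. We are free to replace $F(x)$ by $F(x+c)$
with $c\in\Q$. In each case below we write $F=\lambda P+\nu$ and $a=\lambda b+\nu$.

We will use the following observation. Suppose that $E=\Q\big(u,\sqrt{\Delta(u)}\big)$,
where $\Delta\in\Q[u]$ has even degree and its leading coefficient is not a square. Then
\emph{exactly two roots of $\Delta$ have odd multiplicity}. Indeed, if there were none,
then $E$ would contain an irrational number, and if there were four or more, then $E$
would have positive genus. In particular, if $\deg\Delta=4$, then $\Delta$ has a unique
multiple root, and this root is rational.

If $|S|=1$, we are in case 1. Consider the possibilities of Theorem \ref{class} in turn.

\smallskip
Let $(n,m)=(4,2)$. We may assume that $P=(x^2+r)^2$ and that the blocks are the pairs of
opposite roots. Then $P(x)-b=\phi(x)\phi(-x)$. Writing $\phi=x^2+2ux+w$, we find
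$w=r+2u^2$ and $b=r^2-w^2$. This is case 2.

\smallskip
Let $n=5$, $P=x^5+a_4x^4+\dots+a_0$ and $\phi=x^2-ux+w$. The remainder of $P$ on division
by $\phi$ does not depend on $x$ if and only if
\begin{equation}\label{five}
w^2-(3u^2+2a_4u+a_3)w+u^4+a_4u^3+a_3u^2+a_2u+a_1=0.
\end{equation}
The discriminant of this equation with respect to $w$ is
$$\Delta=5u^4+8a_4u^3+(4a_4^2+2a_3)u^2+4(a_3a_4-a_2)u+a_3^2-4a_1,$$
and $E=\Q(u,\sqrt\Delta)$. So $\Delta$ has a rational multiple root $u_0$. Replacing $x$ by
$x+u_0/2$, we may assume that $u_0=0$. Then $a_2=a_3a_4$ and $4a_1=a_3^2$. Setting $a_4=s$,
$a_3=-2r$ and adjusting $\nu$, we obtain
$$P=(x^2-r)^2(x+s),\qquad \Delta=u^2(5u^2+8su+4s^2-4r).$$
The value $u=0$ gives at most one $a$. For $u\ne0$, solving \eqref{five} and computing the
remainder, we arrive at case 3.

\smallskip
Let $(n,m)=(8,2)$. We may assume that $P=x^8+a_3x^6+a_2x^4+a_1x^2$ and that the blocks are
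the pairs of opposite roots. Write $\phi=x^4+ux^3+e_2x^2+e_3x+e_4$. The equality
$P(x)-b=\phi(x)\phi(-x)$ means that
$$a_3=2e_2-u^2,\quad a_2=e_2^2+2e_4-2ue_3,\quad a_1=2e_2e_4-e_3^2,\quad b=-e_4^2.$$
Eliminating $e_4$, we get
$$e_2=\frac{u^2+a_3}2,\qquad (e_3-ue_2)^2=\Phi(e_2),\qquad\text{where }\
\Phi(y)=y^3-a_3y^2+a_2y-a_1.$$
Thus $E=\Q(u,\sqrt\Delta)$, where $\Delta=\Phi\big((u^2+a_3)/2\big)$ has leading
coefficient $1/8$. If $\Phi$ had three distinct roots, two of them would differ from
$a_3/2$, and $\Delta$ would have four simple roots. Hence $\Phi=(y-r)^2(y-s)$ with
$r,s\in\Q$, that is,
$$P=x^2(x^2+r)^2(x^2+s).$$
The equality $e_2=r$ holds for finitely many $a$ only. Otherwise put
$v=(e_3-ue_2)/(e_2-r)$. Then $e_2=v^2+s$ and $u^2-2v^2=s-2r$, and
$$2e_4=(e_2-r)(3e_2-r-2s+2uv)=(u^2-v^2+r)\big((u+v)^2+r\big).$$
This is case 4.

\smallskip
Finally, let $(n,m)=(8,4)$. We may assume that $P=Q^2$, where
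$Q=x^4+a_3x^3+a_2x^2+a_1x+a_0$, and that $Q$ takes opposite constant values on the two
blocks. The sum of the values of $Q$ at the roots of $\phi=x^2-ux+w$ is then zero, that is,
\begin{equation}\label{eight}
2w^2-(4u^2+3a_3u+2a_2)w+u^4+a_3u^3+a_2u^2+a_1u+2a_0=0.
\end{equation}
The discriminant with respect to $w$ is
$$\Delta=8u^4+16a_3u^3+(9a_3^2+8a_2)u^2+(12a_2a_3-8a_1)u+4a_2^2-16a_0.$$
As for $n=5$, we may assume that $u^2$ divides $\Delta$. Setting $a_3=2s$ and $a_2=-2r$, we
obtain
$$Q=(x^2-r)^2+2s(x^3-3rx),\qquad \Delta=4u^2(2u^2+8su+9s^2-4r).$$
By \eqref{eight}, the remainder of $Q$ on division by $\phi$ equals $\kappa\,(x-u/2)$,
where
$$\kappa=u^3+2su^2-2ru-6rs-2(u+s)w.$$
Hence $b=\kappa^2(u^2-4w)/4$. Discarding the value $u=0$ and solving \eqref{eight}, we
arrive at case 5.

\smallskip
Conversely, read backwards, these computations show that in each of the five cases
$P(x)-b$ has a factor over $\Q$ of degree $1$, $2$, $2$, $4$, $2$, respectively. This
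factor is proper, and substituting $h$ into it gives a proper factor of $f(x)-a$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{dyn}.}
By Engstrom's theorem (\cite{en}, \cite[Ch.~1, Theorem 5]{sch}), two left factors of one
polynomial have a common left factor whose degree is the greatest common divisor of their
degrees. By Theorem \ref{main}, all but finitely many $a\in\Red(f^{\circ k})$ lie in
$\Red(F)$ for a left factor $F$ of $f^{\circ k}$ that is indecomposable or has degree $4$,
$5$ or $8$. Here in case 1 we replace $P$ by an indecomposable left factor. Since $\deg F$
divides $(\deg f)^k$, it is not coprime to $\deg f$. If it equals $4$, $5$ or $8$, it
divides $(\deg f)^3$. In both situations $F$ is a left factor of $f^{\circ3}$, so
$a\in\Red(f^{\circ3})$.

For $f=x^2-1$ we have $f^{\circ3}=x^4(x^2-2)^2-1$, which falls under case 4 with $r=-2$,
$s=0$. The equation $u^2-2v^2=4$ has infinitely many solutions in positive even integers.
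They give infinitely many elements $a=-1-e_4^2$ of $\Red(f^{\circ3})$ with
$e_4\in\Z\setminus\{0\}$. On the other hand, the polynomial
$$f^{\circ2}(x)-a=(x^2-1)^2+e_4^2$$
is irreducible. Indeed, it has no real roots, and as a quadratic in $x^2$ it has negative
discriminant. So a factorization would have the form $\phi(x)\phi(-x)$, whereas the
constant term $1+e_4^2$ is not a square. \qed

\medskip
In the last example, the degrees of all factors of $f^{\circ3}(x)-a$ are divisible by
four, and the proper left factors of $f^{\circ 3}$ have irreducible fibers over $a$. Hence
these integers are covered by case 4 only. For instance,
$$x^4(x^2-2)^2+324=(x^4+6x^3+16x^2+24x+18)(x^4-6x^3+16x^2-24x+18).$$

To see that case 5 is needed as well, take $f=x^6(x+2)^2$, so that $r=0$ and $s=1$. The
integer solutions of $v^2-2(u+2)^2=1$ have even $u$ and give infinitely many integers $a$.
All but finitely many of them are negative, because $u^2-4w=-3u^2-6u-2uv<0$ for large
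$|u|$. For example, $x^2+4x+16$ divides $f(x)+49152$. The roots of $f$, counted with
multiplicities, have no center of symmetry, so $f$ is not a polynomial in a quadratic
polynomial. Therefore cases 2 and 4 do not apply. Case 3 is excluded by the degree, and
case 1 gives only non-negative integers.

\end{document}
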